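# The KP-I equation on the torus: global well-posedness in the energy space and sharp regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KP-I equation is unconditionally globally well-posed in the energy space on every rectangular two-dimensional torus. We also prove local well-posedness in $H^{s,0}$ for $s\ge1$, and norm inflation for $\frac12\le s<1$. Both the positive and the negative results use the fact that KP-I resonances compose like matrix entries.

## 1. Introduction

Fix $\gamma>0$ and let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)\times(\mathbb R/2\pi\gamma^{-1}\mathbb Z)$, with normalized measure. We study real solutions of
$$u_t+u_{xxx}-\partial_x^{-1}u_{yy}+uu_x=0,\qquad u(0)=\phi .\tag{1.1}$$
Scaling reduces every rectangular torus to this form. Data and solutions have zero mean in $x$, so their frequencies $k=(\xi,\eta)$ lie in $\Gamma=(\mathbb Z\setminus\{0\})\times\gamma\mathbb Z$. A constant mean $c$ is restored by $u\mapsto c+u(t,x-ct,y)$. Put
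$$\|f\|_{H^{s,0}}^2=\sum_\Gamma|\xi|^{2s}|\hat f(k)|^2,\qquad \|f\|_E^2=\sum_\Gamma\Big(\xi^2+\frac{\eta^2}{\xi^2}\Big)|\hat f(k)|^2 .$$
The Hamiltonian is $\mathcal H(f)=\frac12\|f\|_E^2-\frac16\int f^3$, and $E$ is the energy space. A *solution* is a function in $L^\infty_{\rm loc}L^2$ whose Fourier coefficients are locally Lipschitz in time and satisfy
$$\partial_t\hat u=i\omega\hat u-\tfrac{i\xi}2\,\widehat{u^2},\qquad \omega(k)=\xi^3+\eta^2/\xi .$$

### Previous results

On $\mathbb R^2$, Ionescu, Kenig and Tataru [5] proved global well-posedness in the energy space. Guo and Molinet [3] proved unconditional uniqueness there. Local well-posedness in $H^{s,0}(\mathbb R^2)$ for $s>\frac12$ is due to Guo [2] and to Kinoshita, Sanwal and Schippa [6]. Robert [10] proved global well-posedness in the energy space on $\mathbb R\times\mathbb T$.

On $\mathbb T^2$, the best results I know of are the following.

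* Ionescu and Kenig [4] proved global well-posedness in the second energy space, where $u_{xx},\ \partial_x^{-2}u_{yy}\in L^2$.
* Zhang [12] proved local well-posedness in a Besov space $\mathbf B^1_{2,1}$ strictly contained in $E$.
* The flow map is not $C^2$ [6], and norm inflation occurs in Sobolev spaces of negative order (Carles [1]).

An early preprint version of [12] announced global well-posedness in $E$, but the published result is the local Besov theorem. The obstacle is a logarithmic divergence in the sum over low frequencies. Robert [10] calls its removal "an important open problem". See also the recent account in [9, §1.2].

### New results

**Theorem 1.** For every $\phi\in E$, (1.1) has a solution $u\in C(\mathbb R;E)$. On any interval $J\ni0$, it is the only solution in $L^\infty(J;E)$. It conserves $\|u\|_{L^2}$ and $\mathcal H(u)$. For every $T$, the map $\phi\mapsto u$ is continuous from $E$ to $C([-T,T];E)$.

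**Theorem 2.** Let $s\ge1$. There is $c_s>0$ such that, for $R>0$ and $T=\min(1,c_sR^{-4})$, the flow on $E\cap H^{s,0}$ extends uniquely to a continuous map
$$\{\phi\in H^{s,0}:\|\phi\|_{H^{1,0}}\le R\}\to C([-T,T];H^{s,0}).$$
Its values are solutions. Any two of them satisfy, for $|t|\le T$,
$$\|u(t)\|_{H^{s,0}}\le2\|u(0)\|_{H^{s,0}},\qquad \|u(t)-v(t)\|_{L^2}\le2\|u(0)-v(0)\|_{L^2}.$$

**Theorem 3.** Let $\frac12\le s<1$ and $\delta>0$. There are a trigonometric polynomial $\phi$ and a time $0<t<\delta$ such that the solution of Theorem 1 satisfies
$$\|\phi\|_{H^{s,0}}<\delta,\qquad\|u(t)\|_{H^{s,0}}>1/\delta .$$

All three theorems hold for every $\gamma$. Thus the range $s\ge1$ in Theorem 2 cannot be replaced by any larger interval, in contrast with $\mathbb R^2$. We make no claim for $0\le s<\frac12$.

### Method

We use the scheme that Kwak [8] applied to the periodic fifth-order modified KdV equation, which originates in [5]. Fourier restriction norms on frequency-dependent time intervals are combined with frequency-localized energy estimates. The dangerous high–low interaction is treated through the algebra of the resonance function.

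In [8] that interaction is nonresonant and is removed by a correction to the energy. For KP-I it can be resonant. In the parametrization $k=(a-b,\sqrt3(a^2-b^2))$, going back to Zakharov and Schulman [11], the resonances are $(a,b)+(b,c)=(a,c)$. Zhang used related coordinates to estimate single dyadic blocks.

Our main observation is that the index shared by the two *high* frequencies gives an orthogonal decomposition that does not depend on the low frequency. All low frequencies can then be summed at once in $\ell^2$ (Lemma 4). The same algebra produces a matrix Burgers equation inside KP-I, which leads to Theorem 3.

## 2. Preliminaries

Constants may depend on $\gamma$. For dyadic $N\ge1$, let $P_N$ project onto $N\le|\xi|<2N$. A *triad* is a triple $(k_1,k_2,k_3)\in\Gamma^3$ with sum zero.

Since $\sum_\eta(\xi^2+\eta^2/\xi^2)^{-1}\lesssim1$, we have
$$\|P_Nf\|_\infty\lesssim N^{1/2}\|f\|_E,\qquad \|P_Nf\|_2\le\min(\|f\|_2,\,N^{-1}\|f\|_E).$$
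Interpolation and dyadic summation give
$$\|f\|_3\lesssim\|f\|_2^{1/2}\|f\|_E^{1/2},\quad \|f\|_4\lesssim\|f\|_E,\quad \|P_N(fg)\|_2\lesssim N^{-1/2}\|f\|_E\|g\|_E. \tag{2.1}$$
Applying the $L^4$ bound to the functions with coefficients $|\hat f_i|$ gives
$$\sum_{\rm triads}\max_i|\xi_i|\;|\hat f_1(k_1)\hat f_2(k_2)\hat f_3(k_3)|\lesssim\prod_i\|f_i\|_E .\tag{2.2}$$
This justifies all the energy identities below for solutions in $L^\infty E$. The embedding $E\subset L^2$ is compact, because the weight defining $E$ tends to infinity on $\Gamma$.

### Norms in time

Fix $b=\frac7{10}$ and $b'=\frac3{10}$. For $g:(0,1)\to\ell^2(\Gamma)$ and $r\in\{b,b'\}$, let
$$[g]_r^2=\int_0^1\!\!\int_0^1\frac{\|g(t)-g(t')\|^2}{|t-t'|^{1+2r}}\,dt\,dt',\qquad \|g\|_r^2=\|g\|_{L^2}^2+[g]_r^2 .$$
Write the even $2$-periodic extension of $g$ as $\sum_ng_ne^{i\pi nt}$. It is standard that $[g]_r^2\sim\sum|n|^{2r}\|g_n\|^2$. Put $\|g\|_W=\sum\|g_n\|$.

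Given $\lambda\ge1$, let $g^{\rm lo}$ be the part of the series with $|n|\le\lambda/40$, and let $g^{\rm hi}=g-g^{\rm lo}$. Then
$$\|g^{\rm hi}\|_{L^2}\lesssim\lambda^{-r}[g]_r,\qquad \|g\|_W\lesssim\|g\|_b,\qquad\|g^{\rm lo}\|_W\lesssim\lambda^{1/5}\|g\|_{b'} .\tag{2.3}$$
Moreover, for every $t\in[0,1]$,
$$\|g\|_b\lesssim\|g(t)\|+[g]_b,\qquad [g]_b\lesssim\sup_{\|\psi\|_{b'}\le1}\Big|\int_0^1\langle g',\psi\rangle\Big| .\tag{2.4}$$
The second inequality is for Lipschitz $g$, and follows by testing against sine polynomials.

The *profile* of $f(t,x,y)$ is $e^{-it\omega(k)}\hat f(t,k)$. For an interval $I$, let $\|f\|_{r,I}$ and $[f]_{r,I}$ denote the above quantities for the profile, after rescaling $I$ to $(0,1)$. For $I'\subset I$, the definition and (2.3), (2.4) give
$$[f]_{b,I'}\le(|I'|/|I|)^{1/5}[f]_{b,I},\qquad\|f\|_{b,I'}\lesssim\|f\|_{b,I}.\tag{2.5}$$
If $I$ is divided into equal subintervals $I'$, then
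$$\operatorname*{avg}_{I'}\|f\|_{b',I'}^2\le\|f\|_{b',I}^2.\tag{2.6}$$

## 3. Counting resonances

For a triad put $p_i=\eta_i/(\sqrt3\,\xi_i)$, $\Pi=\xi_1\xi_2\xi_3$ and $\Omega=\sum\omega(k_i)$. Since $\sum\xi_i=\sum\xi_ip_i=0$, there is a real number $\theta$ with
$$p_1-p_2=\theta\xi_3,\qquad p_2-p_3=\theta\xi_1,\qquad p_3-p_1=\theta\xi_2.\tag{3.1}$$
We have $\sum\xi_i^3=3\Pi$ and $\sum\xi_ip_i^2=\sum\xi_i(p_i-p_3)^2=-\theta^2\Pi$. Hence
$$\Omega=3\Pi(1-\theta^2),\qquad \big||\theta|-1\big|\le\frac{|\Omega|}{3|\Pi|}.\tag{3.2}$$
If $k_i$ and all three $\xi_j$ are fixed, then by (3.1) the remaining freedom is described as follows:
$$\theta\text{ determines the triad and runs through a progression of step }\sim|\xi_i|/|\Pi|.\tag{3.3}$$

Let $\mathcal T_N$ be the set of triads with $|\xi_1|<2N$ and $N/2\le|\xi_2|,|\xi_3|<2N$. For a set $S$ of triads, let $A(S)$ be the best constant in
$$\sum_S|g_1(k_1)g_2(k_2)g_3(k_3)|\le A(S)\prod_i\|g_i\|_{\ell^2}.$$

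**Lemma 4.** Let $\ell,K\ge1$ be real, and let $S\subset\mathcal T_N\cap\{|\Omega|\le\ell N\}$.

1. If $|\xi_1|\le K$ on $S$, then $A(S)\lesssim(\ell K)^{1/2}$.
2. If $|\xi_1|\ge K$ on $S$, then $A(S)\lesssim\ell^{1/2}+\ell K^{-1/2}$.
3. In all cases, $A(S)\lesssim\ell^{3/4}$.

*Proof.* (1) Fix $k_3$. There are $O(K)$ values of $\xi_1$. By (3.2) and (3.3), each gives $O(1+\ell N/|\xi_3|)=O(\ell)$ triads. Thus $\sum_S|g_3|^2\lesssim\ell K\|g_3\|^2$. Also $\sum_S|g_1g_2|^2\le\|g_1\|^2\|g_2\|^2$. Apply Cauchy–Schwarz.

(2) We may assume $K<2N$. By the reflection $\eta\mapsto-\eta$, it suffices to treat $\theta\ge0$. Then
$$(p_2+\xi_2)-(p_3-\xi_3)=(\theta-1)\xi_1=O(\ell/N),\tag{3.4}$$
$$(p_1+\xi_1)-(p_2-\xi_2)=(\theta-1)\xi_3=O(\ell/K).\tag{3.5}$$
Partition $\mathbb R$ into intervals $J$ of length $\ell/N$. Let $S_J$ be the part of $S$ where $p_2+\xi_2\in J$. By (3.4), on $S_J$ the number $p_3-\xi_3$ lies in a fixed dilate $J^*$ of $J$.

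Fix $J$ and $k_1$. By (3.5), $2\xi_2=(p_2+\xi_2)-(p_2-\xi_2)$ lies in an interval of length $O(\ell/K)$. For each $\xi_2$, the number $\eta_2=\sqrt3\,\xi_2p_2$ lies in an interval of length $O(\ell)$. So $k_1$ occurs in $O(\ell+\ell^2/K)$ triads of $S_J$. Cauchy–Schwarz gives
$$\sum_{S_J}|g_1g_2g_3|\lesssim(\ell+\ell^2/K)^{1/2}\,\|g_1\|\,\|1_{p+\xi\in J}\,g_2\|\,\|1_{p-\xi\in J^*}\,g_3\|.$$
The intervals $J^*$ have bounded overlap, so we can sum over $J$ by Cauchy–Schwarz.

(3) Split $S$ at $|\xi_1|=\ell^{1/2}$. ∎

**Lemma 5.** Let $0<T\le1$, $h=T/N$, $\lambda\ge1$ and $\tau\in\mathbb R$. Fix $k_i$ and all three $\xi_j$. The number of corresponding triads in $\mathcal T_N$ with $h|\Omega|\le\lambda$ and $|h\Omega-\tau|\le1$ is $O\big(\lambda^{1/2}/(h|\xi_i|)\big)$.

*Proof.* By (3.2), $\theta^2$ lies in an interval of length $d=2/(3h|\Pi|)$. The values with $|\theta|\ge\frac12$ lie in two intervals of length at most $d$.

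If some value has $|\theta|<\frac12$, then $h|\Pi|\le\lambda$. Such values lie in two intervals of length at most $d^{1/2}\lesssim d\lambda^{1/2}$. Now use (3.3) and $h|\xi_i|\le2$. ∎

## 4. Trilinear estimates

For an interval $I$ of length $h=T/N$, where $0<T\le1$, put
$$\Lambda_I(f_1,f_2,f_3)=\sum_{\mathcal T_N}\Big|\int_I\hat f_1(t,k_1)\hat f_2(t,k_2)\hat f_3(t,k_3)\,dt\Big| .$$

**Proposition 6.** (a) With $K$ running over dyadic numbers,
$$N\Lambda_I\lesssim T^{1/4}\Big(\|f_1\|_{b,I}+\sum_{K\le N}(N/K)^{1/6}[P_Kf_1]_{b,I}\Big)\|f_2\|_{b,I}\|f_3\|_{b,I}.$$

(b) Suppose $f_i=P_{N_i}f_i$ with $N_1\le N_2\le N_3=N$. Let $\{e,j,l\}=\{1,2,3\}$ and $Q=\min(N_j,N_l)$. Then
$$N\Lambda_I\lesssim T^{1/4}Q^{9/20}\|f_e\|_{b',I}\|f_j\|_{b,I}\|f_l\|_{b,I}.$$

*Proof.* Let $a_i$ be the rescaled profiles, and write
$$\mathcal J_S(c_1,c_2,c_3)=\sum_S\Big|\int_0^1e^{ih\Omega t}\prod_ic_i(t,k_i)\,dt\Big|.$$
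Then $N\Lambda_I=T\mathcal J_{\mathcal T_N}(a_1,a_2,a_3)$, so we may lose a factor $T^{-3/4}$ in estimating $\mathcal J$.

Divide $\mathcal T_N$ into $S_1=\{h|\Omega|\le1\}$ and $S_\lambda=\{\lambda/2<h|\Omega|\le\lambda\}$, for dyadic $\lambda\ge2$. Lemma 4 applies to $S_\lambda$ with $\ell=\lambda/T$.

**Basic bounds.** For $S\subset S_\lambda$ and $\{i,j,l\}=\{1,2,3\}$ we have
$$\mathcal J_S(a_1^{\rm lo},a_2^{\rm lo},a_3^{\rm lo})\lesssim\lambda^{-1}A(S)\prod_i\|a_i^{\rm lo}\|_W,\tag{4.1}$$
$$\mathcal J_S(c_1,c_2,c_3)\le A(S)\|c_i\|_{L^2}\|c_j\|_{L^2}\|c_l\|_W.\tag{4.2}$$
For (4.1), expand in Fourier series. When $\lambda\ge2$, each resulting phase has size at least $\lambda/4$, and when $\lambda=1$ the bound is trivial. For (4.2), apply Hölder's inequality in $t$ to each triad.

Next let $B_i$ bound the number of triads in $S$ with $k_i$ fixed and $|h\Omega-\tau|\le1$, uniformly in $k_i$ and $\tau$. Put $G(\tau,k)=\int_0^1e^{i\tau t}c_i(t,k)\,dt$. By Sobolev embedding and Plancherel's theorem,
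$$\sum_k\sum_{n\in\mathbb Z}\sup_{|\tau-n|\le1}|G(\tau,k)|^2\lesssim\|c_i\|_{L^2}^2.$$
Hence $\sum_S|G(h\Omega+\tau_0,k_i)|^2\lesssim B_i\|c_i\|_{L^2}^2$ for every $\tau_0$. Expanding $c_j,c_l$ in Fourier series and applying Cauchy–Schwarz on $S$ gives
$$\mathcal J_S\lesssim B_i^{1/2}\|c_i\|_{L^2}\|c_j\|_W\|c_l\|_W.$$
Together with Lemma 5, this yields
$$\mathcal J_S\lesssim(K\lambda^{1/2}/T)^{1/2}\|c_i\|_{L^2}\|c_j\|_b\|c_l\|_b\quad\text{if } i\ne1\text{ and }|\xi_1|\le 2K\text{ on }S,\tag{4.3}$$
$$\mathcal J_S\lesssim(N\lambda^{1/2}/T)^{1/2}\|c_1\|_{L^2}\|c_2\|_b\|c_3\|_b\quad\text{if }K\le|\xi_1|<2K\text{ on }S.\tag{4.4}$$
To obtain (4.4), first restrict $\xi_2$ to an interval of length $K$. Then $B_1\lesssim K\cdot\lambda^{1/2}/(hK)$, and $\xi_3$ lies in a corresponding interval of length $O(K)$. Sum over the intervals by Cauchy–Schwarz, using that $\|\cdot\|_b^2$ is additive over disjoint frequency sets.

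On $S_\lambda$ we decompose, for a chosen order $i,j,l$ of the indices,
$$a_ia_ja_l=a_i^{\rm hi}a_ja_l+a_i^{\rm lo}a_j^{\rm hi}a_l+a_i^{\rm lo}a_j^{\rm lo}a_l^{\rm hi}+a_i^{\rm lo}a_j^{\rm lo}a_l^{\rm lo}.\tag{4.5}$$
Below we use (2.3) throughout, and record only the constants multiplying the norms.

**Proof of (a).** Use any order. By (4.1), the last term of (4.5) contributes $\sum_\lambda\lambda^{-1}\ell^{3/4}\lesssim T^{-3/4}$.

For a term containing $a_2^{\rm hi}$ or $a_3^{\rm hi}$, split at $|\xi_1|=K:=\lambda^{3/4}T^{-1/2}$. Below this threshold use (4.3). Above it use (4.2) and Lemma 4(2). Both give $T^{-3/4}\lambda^{5/8-7/10}$, which is summable in $\lambda$.

For the term containing $a_1^{\rm hi}$, decompose into blocks $K\le|\xi_1|<2K$. By (4.2), (4.4) and Lemma 4, each block contributes $\lambda^{-7/10}[P_Kf_1]_{b,I}$ times
$$\begin{aligned}
&\min\big\{\ell^{1/2}+\ell K^{-1/2},\ (\ell K)^{1/2},\ (N\lambda^{1/2}/T)^{1/2}\big\}\\
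&\qquad\le\ell^{1/2}+(\ell K^{-1/2})^{1/2}(\ell K)^{1/12}(N\lambda^{1/2}/T)^{1/6}
\lesssim T^{-3/4}\lambda^{2/3}(N/K)^{1/6}.
\end{aligned}$$
Since $\frac23<\frac7{10}$, the sum over $\lambda$ converges.

**Proof of (b).** Use (4.5) with $i=e$. Note that $Q=N_1$ if $e\ne1$, and $Q\sim N$ if $e=1$. By (4.2)–(4.4), the first term contributes
$$\sum_\lambda\lambda^{-3/10}\min\{\ell^{3/4},(Q\lambda^{1/2}/T)^{1/2}\}\lesssim T^{-3/4}Q^{9/20},$$
as one sees by splitting at $\lambda=Q$.

For each of the two middle terms, use (4.2) with $a_e^{\rm lo}$ and the factor marked "hi" in $L^2$. The geometric mean of Lemma 4(1) and 4(3) gives $\sum_\lambda\lambda^{-7/10}\ell^{5/8}N_1^{1/4}\lesssim T^{-3/4}Q^{1/4}$.

The last term contributes $\sum_\lambda\lambda^{-1+1/5}\ell^{3/4}\lesssim T^{-3/4}$. ∎

Let $\mathcal D_N$ be the partition of $[0,T]$ into $N$ equal intervals. Define
$$\nu_{N,\infty}(f)=\max_{I\in\mathcal D_N}\|P_Nf\|_{b,I},\qquad \nu_{N,2}(f)=\Big(\operatorname*{avg}_{I\in\mathcal D_N}\|P_Nf\|_{b,I}^2\Big)^{1/2},$$
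$$\|f\|_Y=\sup_{[0,T]}\|f(t)\|_2+\sup_N\nu_{N,\infty}(f),\qquad\|f\|_Z^2=\sum_N\nu_{N,2}(f)^2 .$$
The next estimate is the one that removes the logarithmic divergence.

**Corollary 7.** For $0<T\le1$,
$$\sum_{\substack{\rm triads\\|\xi_1|\le|\xi_2|\le|\xi_3|}}\Big|\int_0^T\hat f_1(k_1)\hat f_2(k_2)\hat f_3(k_3)\,dt\Big|\lesssim T^{1/4}\|f_1\|_Y\|f_2\|_Z\|f_3\|_Z .$$

*Proof.* The triads in the sum with $N\le|\xi_3|<2N$ belong to $\mathcal T_N$. On each $I\in\mathcal D_N$, apply Proposition 6(a) to $\sum_{K\le N}P_Kf_1$, $(P_{N/2}+P_N)f_2$ and $P_Nf_3$, where $P_{1/2}=0$.

By (2.5), $[P_Kf_1]_{b,I}\le(K/N)^{1/5}\|f_1\|_Y$. Since $\frac15>\frac16$, this and (2.4) show that the bracket in Proposition 6(a) is $O(\|f_1\|_Y)$. Sum over $I$ and then over $N$ by Cauchy–Schwarz. ∎

## 5. Estimates for solutions

Call a dyadic triple *compatible* if its largest entry is at most twice its second largest. The dyadic sizes in a triad are compatible.

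**Lemma 8.** Let $T\le1$. Let $z,w$ be linear combinations of solutions in $L^\infty([0,T];E)$, and suppose $\partial_t\hat w=i\omega\hat w-i\xi\,\widehat{zw}$. Then, for $q\in\{2,\infty\}$,
$$\nu_{N,q}(w)\lesssim\|P_Nw\|_{L^q(dt/T;L^2)}+T^{1/4}\!\!\sum_{\substack{K,M:\\(K,M,N)\text{ compatible}}}\!\!\min(K,M)^{9/20}\,\nu_{K,\infty}(z)\,\nu_{M,q}(w).\tag{5.1}$$
If $z=w/2$, the sum may be restricted to $K\le M$, and then $M\ge N/2$.

*Proof.* By (2.1), the profile of $P_Nw$ is Lipschitz. For $t\in I\in\mathcal D_N$, (2.4) gives
$$\|P_Nw\|_{b,I}\lesssim\|P_Nw(t)\|_2+N\sup_\varphi\sum_{K,M}\Big|\int_I\!\int_{\mathbb T^2}P_Kz\,P_Mw\,\varphi\Big|,$$
where $\varphi=P_N\varphi$ and $\|\varphi\|_{b',I}\le1$.

Let $N_*=\max(K,M,N)$, and divide $I$ into its $N_*/N$ subintervals $I'\in\mathcal D_{N_*}$. On each of them apply Proposition 6(b), with $\varphi$ in the $b'$ norm. By (2.5) and (2.6), the $(K,M)$ term, including the factor $N$, is at most a constant times
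$$T^{1/4}\min(K,M)^{9/20}\,\nu_{K,\infty}(z)\Big(\operatorname*{avg}_{I'\subset I}\|P_Mw\|_{b,I'}^2\Big)^{1/2}.$$
Take the $L^q(dt/T)$ norm in $t$, and use (2.5) once more. The last assertion follows from the symmetry of $w^2$. ∎

For $\sigma\ge1$, call $m:[1,\infty)\to(0,\infty)$ a *$\sigma$-weight* if $m$ is nondecreasing and $m(r)r^{-\sigma}$ is nonincreasing. We write $mu$ for the function with coefficients $m(|\xi|)\hat u$. If $m$ is a $\sigma$-weight, so is $\min(m,L)$.

**Proposition 9.** For each $\sigma\ge1$ there is $c(\sigma)>0$ with the following property. Let $u,v\in L^\infty([0,T];E)$ be solutions bounded by $R$ in $H^{1,0}$, where $T\le1$ and $T^{1/4}R\le c(\sigma)$. Then, for every $\sigma$-weight $m$,
$$\sup_{[0,T]}\|u-v\|_2\le2\|u(0)-v(0)\|_2,\qquad\sup_{[0,T]}\|mu\|_2\le2\|mu(0)\|_2 .$$

*Proof.* By monotone convergence we may assume that $m$ is bounded.

**Step 1: finiteness.** By (2.1), the profile of $P_Nu$ has Lipschitz constant $O(N^{1/2}\|u\|_{L^\infty E}^2)$. Therefore
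$$\nu_{N,\infty}(u)\le C(u)N^{-1/2}.\tag{5.2}$$
This holds uniformly when $T$ is replaced by any $T'\le T$, and likewise for $v$. It shows that every quantity absorbed below is finite.

**Step 2: the bound $\nu_{N,\infty}(u)\lesssim R/N$.** Let $X(T')=\sum_NN^{9/20}\nu_{N,\infty}(u)$, computed on $[0,T']$. Each term is continuous in $T'$, because the profile of $P_Nu$ is Lipschitz and $b<1$. The series converges uniformly by (5.2). So $X$ is continuous, and
$$X(0+)=\sum_N N^{9/20}\|P_Nu(0)\|_2\lesssim R.$$
Lemma 8, with $w=u$ and $z=u/2$, gives on $[0,T']$
$$\nu_{N,\infty}(u)\lesssim R/N+T^{1/4}X\sum_{M\ge N/2}\nu_{M,\infty}(u).\tag{5.3}$$
Summing, we get $X\lesssim R+T^{1/4}X^2$. By continuity, $X(T)\lesssim R$ if $c(\sigma)$ is small.

Now multiply (5.3) by $\rho_N=\min(N,LN^{1/4})$. We have $\sum_{M\ge N/2}\rho_N/\rho_M\lesssim1$ uniformly in $L$. Absorbing the last term gives $\sup_N\rho_N\nu_{N,\infty}(u)\lesssim R$. Letting $L\to\infty$ proves the claim. The same bound holds for $v$.

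**Step 3: the $Y$ and $Z$ norms.** Lemma 8 applies to $w=u-v$ and $z=(u+v)/2$. Summing over those $K$ for which $(K,M,N)$ is compatible, we have
$$\sum_K\min(K,M)^{9/20}K^{-1}\lesssim\kappa(N,M):=\min(N/M,M/N)^{1/2}.$$
Indeed, the sum is always $O(1)$. If $M$ and $N$ differ by a factor of at least $4$, then $K\sim\max(M,N)$, and the sum is $O(\max(M,N)^{-11/20})$. Thus
$$\nu_{N,q}(w)\lesssim\|P_Nw\|_{L^q(dt/T;L^2)}+T^{1/4}R\sum_M\kappa(N,M)\,\nu_{M,q}(w).$$
The kernel $\kappa$ is bounded on $\ell^2$ and on $\ell^\infty$. Absorbing gives
$$\|w\|_Y+\|w\|_Z\lesssim\sup\|w\|_2.\tag{5.4}$$
The same kernel inequality holds for $u$ in place of $w$, with the sum restricted to $M\ge N/2$. In that range $m(N)\le2^\sigma m(M)$, so
$$\|mu\|_Z\lesssim_\sigma\sup\|mu\|_2 .\tag{5.5}$$
Apply (5.5) to the weights $\min(r,L)$ and let $L\to\infty$. Together with Step 2, this gives
$$\|u_x\|_Y+\|u_x\|_Z+\|v_x\|_Y+\|v_x\|_Z\lesssim R.\tag{5.6}$$

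**Step 4: energy estimates.** We have $\frac d{dt}\|w\|_2^2=-\int z_xw^2$. Split the triads according to the order of the $|\xi_i|$. Corollary 7, (5.4) and (5.6) give
$$\|w(T)\|_2^2\le\|w(0)\|_2^2+CT^{1/4}R\sup\|w\|_2^2 .$$

Next let $\mu(\xi)=\xi\,m(|\xi|)^2$. Symmetrization gives
$$\frac d{dt}\|mu\|_2^2=\frac i3\sum_{\rm triads}\big(\mu(\xi_1)+\mu(\xi_2)+\mu(\xi_3)\big)\hat u(k_1)\hat u(k_2)\hat u(k_3).$$
If $|\xi_1|\le|\xi_2|\le|\xi_3|$, then $\xi_2$ and $\xi_3$ have opposite signs and $|\xi_3|=|\xi_1|+|\xi_2|$. The function $\mu$ is odd, and $0\le\mu'\le(1+2\sigma)m^2$ almost everywhere on $[1,\infty)$. Hence
$$|\mu(\xi_1)+\mu(\xi_2)+\mu(\xi_3)|\lesssim_\sigma|\xi_1|\,m(|\xi_2|)\,m(|\xi_3|).$$
Corollary 7, (5.5) and (5.6) now give
$$\|mu(T)\|_2^2\le\|mu(0)\|_2^2+C_\sigma T^{1/4}R\sup\|mu\|_2^2 .$$
Both energy inequalities also hold with $T$ replaced by any $t\in(0,T]$. Take suprema and absorb. ∎

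The symmetry $(t,x)\mapsto(-t,-x)$ gives the same statement backward in time.

## 6. Well-posedness

**Proof of Theorem 1.** Project the equation and the datum onto $\{|\xi|,|\eta|\le n\}$. The resulting ordinary differential equation conserves the $L^2$ norm and $\mathcal H$. By (2.1),
$$\tfrac12\|f\|_E^2\le\mathcal H(f)+C\|f\|_2^{3/2}\|f\|_E^{3/2}.\tag{6.1}$$
So the approximate solutions are global and bounded in $L^\infty(\mathbb R;E)$. Each Fourier coefficient is Lipschitz in time, uniformly in $n$.

By the compactness of $E\subset L^2$, a subsequence converges in $C_{\rm loc}(\mathbb R;L^2)$, and hence in $C_{\rm loc}(\mathbb R;L^3)$. The limit $u\in L^\infty(\mathbb R;E)$ is a solution, with $\|u(t)\|_2=\|\phi\|_2$ and $\mathcal H(u(t))\le\mathcal H(\phi)$.

Iterating Proposition 9 gives uniqueness in $L^\infty(J;E)$. Applying the construction backward from $u(t)$ and using uniqueness gives $\mathcal H(\phi)\le\mathcal H(u(t))$. Thus $\mathcal H$ is conserved.

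Let $\phi_n\to\phi$ in $E$ and $t_n\to t$. The corresponding solutions $u_n$ are uniformly bounded in $E$, by (6.1). Iterating Proposition 9 gives $u_n(t_n)\to u(t)$ in $L^2$. The convergence therefore also holds in $L^3$ and weakly in $E$. Moreover,
$$\|u_n(t_n)\|_E^2=2\mathcal H(\phi_n)+\tfrac13\int u_n(t_n)^3\longrightarrow\|u(t)\|_E^2 .$$
So the convergence is strong in $E$. This joint continuity in $(t,\phi)$ proves the remaining assertions. ∎

**Proof of Theorem 2.** Take $\sigma=s+1$ and $c_s=(c(\sigma)/3)^4$. Let $\phi\in E$ with $\|\phi\|_{H^{1,0}}\le R$. As long as $\|u(t)\|_{H^{1,0}}\le3R$ and $|t|\le T$, Proposition 9 with $m(r)=r$ improves this bound to $2R$. By continuity, both conclusions of Proposition 9 hold on $[-T,T]$.

For general $\phi$, the solutions whose data are the Fourier truncations of $\phi$ are therefore Cauchy in $C([-T,T];L^2)$. Their limit is a solution. Both conclusions of Proposition 9 pass to the limit.

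For continuity we use an unbounded weight, an idea of Koch and Tzvetkov [7]. Let $\phi_n\to\phi$ in $H^{s,0}$ within the stated set. Choose $1\le r_j\uparrow\infty$ so that the parts of all these data with $|\xi|>r_j$ have $H^{s,0}$ norm at most $4^{-j}$. Put
$$m(r)=r^s\inf_{j\ge1}2^j\max(1,r/r_j).$$
This is an $(s+1)$-weight, and $m(r)/r^s\to\infty$. Since $m(r)\le2^jr^s$ for $r\le r_j$, the norms $\|m\phi_n\|_2$ and $\|m\phi\|_2$ are uniformly bounded.

The weighted estimate makes the high-$\xi$ tails of all the solutions small in $H^{s,0}$, uniformly in $n$ and $t$. So continuity in time and convergence, which we know in $L^2$, also hold in $H^{s,0}$. The extension is unique by density. ∎

## 7. Norm inflation

Fix $\frac12\le s<1$. For $n\times n$ matrices put $|F|_s^2=\sum_{j,l}|j-l|^{2s}|F_{jl}|^2$, and let $D=\operatorname{diag}(1,\dots,n)$. Consider the resonant system
$$F'=-i[D,F^2].\tag{7.1}$$
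It preserves Hermitian matrices with zero diagonal and conserves $\operatorname{tr}F^2$. Such solutions are therefore global.

**Lemma 10.** For every $Q$ there are $n$, $\tau\in(0,1)$ and a Hermitian solution of (7.1) with zero diagonal such that $|F(\tau)|_s>Q|F(0)|_s>0$.

*Proof.* Choose a smooth, odd, $2\pi$-periodic function $\psi_0$ such that
$$\psi_0'\ge-\tfrac12,\qquad \psi_0(x)=-\tfrac x2\text{ on }[0,1],\qquad\psi_0\le-\tfrac12\text{ on }[1,2],\qquad\psi_0(2)=-\tfrac12 .$$
Solve $\psi_t+(\psi^2)_x=0$ along the characteristics $x+2t\psi_0(x)$. The solution is smooth and odd for $0\le t<1$, and $\psi(t)\le-\frac12$ on $[1-t,1]$. Consequently
$$\|\psi(t)\|_{\dot H^s}^2\ge\|\psi(t)\|_{\dot H^{1/2}}^2\gtrsim\iint_{[1-t,1]^2}\frac{dx\,dx'}{(x+x')^2}\longrightarrow\infty\qquad(t\uparrow1).$$
Fix $\tau<1$ with $\|\psi(\tau)\|_{\dot H^s}>Q\|\psi_0\|_{\dot H^s}$.

Put $G_{jl}(t)=\hat\psi(t,j-l)$ for $1\le j,l\le n$. Then $G'=-i[D,G^2]+\mathcal R$, where
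$$\mathcal R_{jl}=-i(j-l)\sum_{r\notin[1,n]}\hat\psi(j-r)\hat\psi(r-l).$$
Let $d_j=\min(j,n+1-j)$. Smoothness gives $|\mathcal R_{jl}|\lesssim_\tau(d_jd_l)^{-1}$ on $[0,\tau]$. So the Hilbert–Schmidt norm of $\mathcal R$ is bounded independently of $n$.

Let $F$ solve (7.1) with $F(0)=G(0)$, and put $V=F-G$. By cyclicity of the trace,
$$\tfrac d{dt}\operatorname{tr}V^2=-2i\operatorname{tr}(V^2[D,G])-2\operatorname{tr}(V\mathcal R).$$
The matrix $[D,G]$ is a Toeplitz matrix with symbol $-i\psi_x$, so its operator norm is at most $\|\psi_x\|_\infty$. Gronwall's inequality gives $\|V(\tau)\|_{HS}=O_\tau(1)$.

Considering finitely many diagonals at a time, we obtain
$$\liminf_{n\to\infty}n^{-1}|F(\tau)|_s^2\ge\|\psi(\tau)\|_{\dot H^s}^2.$$
Also $n^{-1}|F(0)|_s^2\le\|\psi_0\|_{\dot H^s}^2$. Take $n$ large. ∎

**Proof of Theorem 3.** Take $n,\tau,F$ from Lemma 10 with $Q=4\delta^{-2}$. Let $N\to\infty$ through the integers, and put
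$$\varepsilon=\frac{\delta}{2|F(0)|_s}\,N^{-s},\qquad t_N=\frac{\tau}{\varepsilon N}.$$
Since $s<1$, we have $t_N\to0$. From now on, constants may depend on everything except $N$.

**Step 1: nearly resonant frequencies on any torus.** Fix $s<s_1<s_2<1$. Put $\alpha=\sqrt3/\gamma$ and $J_j=\mathbb Z\cap[jN,jN+N^{s_2}]$ for $1\le j\le n$.

Choose $(\beta,c)$ uniformly in $[0,1]^2$. As $a$ ranges over $\mathbb Z$, the random variables $\alpha a^2+\beta a+c \bmod1$ are uniform and pairwise independent. By Chebyshev's inequality, the probability that none of those with $a\in J_j$ lies within $N^{-s_1}$ of $0$ is $O(N^{s_1-s_2})$. So for large $N$ there are $\beta,c$ and integers $a_j\in J_j$, $m_j$ such that
$$|m_j-\alpha a_j^2-\beta a_j-c|\le N^{-s_1}\qquad(1\le j\le n).$$

Set $x_j=a_j+\beta/(2\alpha)$. For $j\ne l$ define
$$k_{jl}=\big(a_j-a_l,\ \gamma(m_j-m_l)\big)\in\Gamma,\qquad\varpi_{jl}=4(x_j^3-x_l^3).$$
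In the notation of Section 3,
$$\xi_{jl}=x_j-x_l=N(j-l)+o(N),\qquad p_{jl}=x_j+x_l+O(N^{-1-s_1}).$$
In particular, the $k_{jl}$ are distinct. Since $\omega=\xi^3+3\xi p^2$,
$$\omega(k_{jl})=\varpi_{jl}+O(N^{1-s_1})=\varpi_{jl}+o(\varepsilon N).\tag{7.2}$$
Also $k_{jr}+k_{rl}=k_{jl}$ and $\varpi_{jr}+\varpi_{rl}=\varpi_{jl}$.

All other interactions are far from resonant. Let $k_1=k_{jl}$ and $k_2=k_{j'l'}$, with $l\ne j'$ and $j\ne l'$. Suppose $\xi_3=-\xi_1-\xi_2\ne0$. By (3.1) and (3.2),
$$\Omega=\frac{3\xi_1\xi_2}{\xi_3}(\xi_3-p_1+p_2)(\xi_3+p_1-p_2).$$
The last two factors are $2(x_{l'}-x_j)+o(1)$ and $2(x_l-x_{j'})+o(1)$. Hence $|\Omega|\gtrsim N^3$, and
$$|\varpi_{jl}+\varpi_{j'l'}-\omega(k_{jl}+k_{j'l'})|\gtrsim N^3.\tag{7.3}$$

**Step 2: an approximate solution.** Let $\mathcal L=\partial_t+\partial_x^3-\partial_x^{-1}\partial_y^2$, and define the real function
$$v=\varepsilon\sum_{j\ne l}F_{jl}(\varepsilon Nt)\,e_{jl},\qquad e_{jl}=e^{i(k_{jl}\cdot(x,y)+\varpi_{jl}t)}.$$
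In $vv_x=\frac12\partial_x(v^2)$, the products with zero $x$-frequency vanish. The remaining products $e_{jl}e_{j'l'}$ with $l=j'$ or $j=l'$ contribute
$$i\varepsilon^2\sum_{j\ne l}\xi_{jl}(F^2)_{jl}\,e_{jl}.$$
By (7.1) and (7.2), this cancels $\mathcal Lv$ up to $o(\varepsilon^2N)$ in $L^2$, uniformly on $[0,t_N]$.

The rest of $vv_x$ consists of boundedly many terms $g(t)e^{i(k\cdot(x,y)+\varpi t)}$. They satisfy $g=O(\varepsilon^2N)$, $g'=O(\varepsilon^3N^2)$ and $|\xi|\lesssim N$. By (7.3), $|\varpi-\omega(k)|\gtrsim N^3$. Define
$$U=v-\sum\frac{g(t)}{i(\varpi-\omega(k))}\,e^{i(k\cdot(x,y)+\varpi t)} .$$
The correction is real, has size $O(\varepsilon^2N^{-2})$, and cancels these terms. The new errors it creates are $O(\varepsilon^3N^{-1})$. So, uniformly on $[0,t_N]$, the residual $r=\mathcal LU+UU_x$ satisfies
$$\|r\|_2=o(\varepsilon^2N),\qquad\text{and also}\quad\|U_x\|_\infty\lesssim\varepsilon N .$$

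**Step 3: comparison.** Let $u$ be the solution with datum $\phi=v(0)$, and put $w=u-U$. By (2.2) we may compute
$$\frac d{dt}\|w\|_2^2=-\int U_xw^2-2\int rw .$$
Since $\varepsilon Nt_N=\tau$, Gronwall's inequality gives $\|u(t_N)-v(t_N)\|_2=o(\varepsilon)$. Keeping only the frequencies $k_{jl}$, we obtain
$$\|u(t_N)\|_{H^{s,0}}\ge(1-o(1))\,\varepsilon N^s|F(\tau)|_s\ge(1-o(1))\,\frac2\delta .$$
On the other hand, $\|\phi\|_{H^{s,0}}\to\delta/2$. Taking $N$ large completes the proof. ∎
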